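# Vesture and the Equilibrium of Non-Extremal Black Holes in Kaluza–Klein and Dilaton–Axion Gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We apply the vesture (dressing) method for axially symmetric harmonic maps, with poles on the real line, to the black hole balance problem in four-dimensional Kaluza–Klein theory and in Einstein–Maxwell–dilaton–axion theory. The problem reduces to a linear algebraic system, which we prove to be solvable on the entire closed half-plane when the black holes are far apart. It follows that both theories have regular, asymptotically flat, stationary solutions with any number of non-degenerate horizons, whose surface gravities can be prescribed arbitrarily. The solutions have no struts, Misner strings, naked singularities or closed causal curves. Black hole uniqueness for disconnected horizons, recently established in vacuum, therefore fails in both theories.

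## 1. Introduction

In the theory of Newton and Coulomb, two bodies can be kept at rest simply by charging them. In general relativity a horizon limits the charge that a body can carry, and whether several black holes can be in equilibrium is a difficult question, known as the *balance problem* (see [18] for a survey). Bach and Weyl [2] found that two static vacuum black holes must be held apart by a conical singularity, or *strut*. Rotation does not remove the strut. This was shown for two black holes in [22, 8], and for any number by Han, Khuri, Weinstein and Xiong [15]. The same authors have extended their uniqueness theorem to the Einstein–Maxwell equations, subject to hypotheses on the asymptotics of the associated harmonic map [16]. The known equilibria of that theory are the Majumdar–Papapetrou solutions, whose horizons are *degenerate*, i.e. have zero surface gravity.

The vacuum and Einstein–Maxwell equations are the first members of a list of theories whose stationary axisymmetric solutions are harmonic maps into symmetric spaces [6]. The two simplest members containing scalar fields are *Kaluza–Klein theory*,

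$$L=\mathbf R-2|d\Phi|^2-e^{-2\sqrt3\,\Phi}F_{\mu\nu}F^{\mu\nu},\tag{1}$$

and the *dilaton–axion theory* arising from the heterotic string,

$$L=\mathbf R-2|d\Phi|^2-\tfrac12e^{4\Phi}|d\mathsf a|^2-e^{-2\Phi}F_{\mu\nu}F^{\mu\nu}-\mathsf a\,F_{\mu\nu}{*F}^{\mu\nu}.\tag{2}$$

Both satisfy the dominant energy condition. Their rotating black holes are known [23, 25], and so are uniqueness theorems for a connected horizon [6, 24, 30]. We show that the connectedness hypothesis cannot be removed. Informally, our result is the following.

**THEOREM.** *In each of the theories (1) and (2), for every $N\ge2$ and all positive numbers $\kappa_1,\dots,\kappa_N$, there is a regular, asymptotically flat, stationary and axisymmetric solution containing exactly $N$ black holes, with surface gravities $\kappa_1,\dots,\kappa_N$. The ratios of their mutual distances, measured in Weyl coordinates, can be prescribed as well.*

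The precise statements are Theorems 3, 4 and 5.

The regular multi-black-hole solutions of these theories of which we are aware are all degenerate (e.g. [27]). Non-degenerate equilibria do exist in five dimensions [11]. With one dimension compactified, black holes can be balanced by a Kaluza–Klein bubble [12], and Camps, Emparan, Figueras, Giusto and Saxena [7] balanced a non-extremal electric black hole against a Kaluza–Klein monopole. The latter work is the closest to ours, and the repulsion we use in theory (1) is the one that operates there. In four dimensions, however, both the bubble and the monopole are naked singularities. Repulsive long-range forces between unlike dilatonic black holes are studied in [10]. Non-extremal bound states have been found in the probe approximation [1] and, for self-interacting scalar hair, numerically [19]. To our knowledge, the theorem above is the first existence proof in either theory for a regular equilibrium with two or more non-degenerate horizons.

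Our method comes from Beheshti and Tahvildar-Zadeh [3], who build on Belinski and Zakharov [4]. They dress a seed harmonic map with a rational matrix, reduce the field equations to linear algebra, and prove by diagonal dominance that the linear system is solvable near infinity. Their poles are non-real, and the spacetimes they obtain have naked singularities. To obtain horizons we use real poles. We encode these in a rational symmetric matrix $P(w)$ with rank-one residues, as in [5, 20], and we extract the metric from $P$ by the weighted factorization of [28, 29]. The scheme is

$$\text{point particles}\ \longrightarrow\ P(w)\ \longrightarrow\ \Psi=\chi\Psi_0\ \xrightarrow{\ \lambda=0\ }\ g .$$

The main point is to write the linear system so that its matrix is an affine function of the distances to the ends of the horizons. Block diagonal dominance then proves invertibility *everywhere*, including the axis and the horizons. Only finitely many regularity conditions remain. At large separation they reduce to the equilibrium equations of point particles under an inverse-square force, whose coefficient can have either sign.

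Section 2 collects the reduction of the field equations, the regularity conditions and the force law. In Section 3 we carry out the vesture and prove that every non-degenerate equilibrium of point particles gives rise to an equilibrium of black holes. In Section 4 we find such equilibria for the theories (1) and (2).

## 2. Stationary Axisymmetric Fields and Harmonic Maps

We treat both theories at once by viewing their solutions as vacuum metrics in dimension $4+n$, where $n=1$ or $2$.

### 2.1 Kaluza–Klein reduction

Consider a metric independent of the coordinates $y^1,\dots,y^n$,

$$\hat{\mathbf g}=\Delta^{-1/2}\mathbf g+G_{ij}(dy^i+\mathcal A^i)(dy^j+\mathcal A^j),\qquad \Delta=\det G,\quad F^i=d\mathcal A^i,$$

where $\mathbf g$ is a four-dimensional Lorentzian metric and $G$ is positive definite. It is Ricci-flat if and only if $(\mathbf g,G,\mathcal A)$ solves the Euler–Lagrange equations of

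$$L=\mathbf R-\tfrac14\operatorname{tr}(G^{-1}\partial_\mu G\,G^{-1}\partial^\mu G)-\tfrac18|d\log\Delta|^2-\tfrac14\Delta^{1/2}G_{ij}F^i_{\mu\nu}F^{j\,\mu\nu}.\tag{3}$$

We use $\hat{\mathbf g}$ only locally, so magnetic charges need not be quantized.

For $n=1$, the substitution $G=e^{-4\Phi/\sqrt3}$, $F^1=2F$ turns (3) into (1). For $n=2$, suppose that a solution satisfies

$$\Delta=1,\qquad G_{ij}{*F^j}=\epsilon_{ij}F^j.\tag{4}$$

Write $G=e^{-2\Phi}(dy^1)^2+e^{2\Phi}(dy^2+\mathsf a\,dy^1)^2$ and $F^1=\sqrt2F$. Then (4) says that $F^2=\sqrt2(e^{-2\Phi}{*F}-\mathsf aF)$. The identity $dF^2=0$ is the Maxwell equation of (2), and substituting $F^2$ in the Einstein and scalar equations of (3) gives those of (2). This six-dimensional origin of (2) is known; see [9].

### 2.2 The harmonic map equation

Let $(x^0,x^1,x^2,\dots)=(\varphi,t,y^1,\dots)$, with $\varphi$ of period $2\pi$, and let

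$$\hat{\mathbf g}=g_{AB}\,dx^Adx^B+e^{2\nu}(d\rho^2+dz^2),\qquad\det g=-\rho^2,$$

where $g$ and $\nu$ depend on $\mathbf x=(\rho,z)$, $\rho>0$. The vacuum equations consist [4, 17] of the axially symmetric harmonic map equation

$$\partial_\rho(\rho J_\rho)+\partial_z(\rho J_z)=0,\qquad J=dg\,g^{-1},\tag{5}$$

and a quadrature for $\nu$, which is integrable by virtue of (5). If $\xi$ is any conformal coordinate, $\partial=\partial/\partial\xi$ and $e^{2\nu}(d\rho^2+dz^2)=e^{2\hat\nu}|d\xi|^2$, the quadrature is

$$2\,\partial\rho\,\partial\hat\nu=\rho\,\partial^2\log\rho+\tfrac14\rho\operatorname{tr}(g^{-1}\partial g)^2.\tag{6}$$

Let $h=(g_{ab})_{a,b\ge1}$ and $V=-\det h$. Where $V>0$ we can write

$$\hat{\mathbf g}=h_{ab}(dx^a+\omega^ad\varphi)(dx^b+\omega^bd\varphi)+V^{-1}\big[\rho^2d\varphi^2+e^{2\gamma}(d\rho^2+dz^2)\big].$$

With $f=V\Delta^{-1/2}$ and $\omega^t=\omega^1$, the four-dimensional metric is then

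$$\mathbf g=-f(dt+\omega^td\varphi)^2+f^{-1}\big[\rho^2d\varphi^2+e^{2\gamma}(d\rho^2+dz^2)\big],\tag{7}$$

and (6) becomes

$$\begin{gathered}\gamma_\rho=\tfrac\rho8(\mathcal T_{\rho\rho}-\mathcal T_{zz}),\qquad\gamma_z=\tfrac\rho4\mathcal T_{\rho z},\\ \mathcal T=\operatorname{tr}(h^{-1}dh)^2+(d\log V)^2+2V\rho^{-2}h_{ab}\,d\omega^ad\omega^b.\end{gathered}\tag{8}$$

### 2.3 Rods and regularity

**Definition 1.** A *regular equilibrium of $N$ non-degenerate black holes* is a stationary axisymmetric real-analytic solution, defined on the product of $\mathbb R$ with the complement of $N$ disjoint closed balls in $\mathbb R^3$, with the following properties.

1. In Cartesian coordinates at infinity, the metric and the scalars differ from the Minkowski metric and from constants by $O(|\mathbf x|^{-1})$, and the field strengths are $O(|\mathbf x|^{-2})$. Derivatives decay correspondingly.
2. The gradient of $t$ is timelike, and the level sets of $t$ are Cauchy surfaces.
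3. At each of the $N$ boundary spheres, all fields extend analytically across a bifurcate Killing horizon.

Fix real numbers $w_1<\dots<w_{2N}$ and put $r_k=\sqrt{\rho^2+(z-w_k)^2}$. The $w_k$ cut the line $\rho=0$ into *rods*. We call $(w_{2j-1},w_{2j})$ the $j$-th *horizon rod*. The others are the *axis rods*, numbered $0,\dots,N$ from below. We say that $g$ is *rod-analytic* if, near each point of the closed half-plane, it is an analytic function of $\rho^2,z,r_1,\dots,r_{2N}$.

Near $w_k$ we use the coordinate $\xi=\xi_1+i\xi_2$ defined by $z-w_k+i\rho=\xi^2/2$. Then $\rho=\xi_1\xi_2$, and a rod-analytic $g$ is analytic in $(\xi_1^2,\xi_2^2)$. The next two statements belong to the standard theory of rods (cf. [17]). We prove them in the form that we need.

**Lemma 1.** *Let $g$ be a rod-analytic symmetric solution of (5) with $\det g=-\rho^2$. On each rod the kernel of $g$ is spanned by a constant vector $\ell$, the function $\nu$ is analytic in $(\rho^2,z)$, and*

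$$c(\ell)=\lim_{\rho\to0}\frac{g(\ell,\ell)}{\rho^2e^{2\nu}}$$

*is a non-zero constant. Suppose that the kernel vectors $\ell_1,\ell_2$ of the rods $\xi_1=0$ and $\xi_2=0$ meeting at $w_k$ are independent. Then $\hat\nu$ and $\alpha_m=g(\ell_m,\ell_m)/\xi_m^2$ are analytic in $(\xi_1^2,\xi_2^2)$ near $w_k$, and $\alpha_m=c(\ell_m)e^{2\hat\nu}$ on $\xi_m=0$.*

*Proof.* On a rod, $\det g$ has a simple zero in $\rho^2$. So the kernel is a line, spanned by some $\ell(z)$, and $\rho^2g^{-1}=\mu\,\ell\ell^T+O(\rho^2)$ with $\mu\neq0$. The coefficient of $\rho^{-1}$ in the transpose of (5) shows that $\mu\,\ell\ell^Tg_z=-\mu\,\ell\ell_z^Tg$ is constant on the rod. If this matrix is non-zero, its image is the kernel line. If it is zero, $\ell_z$ is parallel to $\ell$. In both cases the line is constant.

Near $w_k$, complete $\ell_1,\ell_2$ to a basis. Since $g(\ell_m,\cdot)$ is divisible by $\xi_m^2$, we have $g=K\tilde gK$ with $K=\operatorname{diag}(\xi_1,\xi_2,I)$. Here $\tilde g$ is analytic and has constant non-zero determinant. For $m=1,2$, the off-diagonal entries in row $m$ of $\tilde g$ and of $\tilde g^{-1}$ are divisible by $\xi_m$. In particular $\alpha_m=\tilde g_{mm}\ne0$. With $\theta=K^{-1}dK$,

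$$\begin{aligned}\operatorname{tr}(g^{-1}dg)^2&=2\operatorname{tr}\theta^2+2\operatorname{tr}(\tilde g^{-1}\theta\tilde g\theta)+4\operatorname{tr}(\theta\tilde g^{-1}d\tilde g)+\operatorname{tr}(\tilde g^{-1}d\tilde g)^2\\&=4\sum_{m=1}^2\Big(\frac{d\xi_m^2}{\xi_m^2}+\frac{d\xi_m}{\xi_m}\frac{d\alpha_m}{\alpha_m}\Big)+\text{analytic},\end{aligned}$$

where $d\xi_m^2$ means $(d\xi_m)^2$. Thus (6) reads

$$-i\xi\,\partial\hat\nu=e,\qquad e=\frac{\xi_2}2\frac{\partial\alpha_1}{\alpha_1}-\frac{i\xi_1}2\frac{\partial\alpha_2}{\alpha_2}+\xi_1\xi_2\cdot(\text{analytic}).\tag{9}$$

The function $\bar\partial\partial\hat\nu=i\bar\partial e/\xi$ is real, and $\xi,\bar\xi$ are coprime in the ring of convergent power series. Hence $\xi$ divides $\bar\partial e$. As $e(0)=0$, it also divides $e$, and so $\hat\nu$ is analytic. It is even in each $\xi_m$, because (6) is invariant under both reflections. Restricting (9) to $\xi_m=0$ shows that $\alpha_me^{-2\hat\nu}$, which equals $c(\ell_m)$, is constant there.

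At an interior point of a rod the same calculation applies with $\xi=\rho+iz$ and $K=\operatorname{diag}(\rho,I)$. There $2\partial\rho=1$, so no division is needed. ∎

Let $X$ be the determinant of the $(\varphi,y)$ block of $g$. Then $g^{tt}=-X/\rho^2$.

**Proposition 1.** *Let $g$ be as in Lemma 1. Assume that*

*(i) $G>0$ on the closed half-plane, and $X>0$ off the closed axis rods;*

*(ii) on each axis rod the kernel is spanned by a vector $\ell\in\partial_\varphi+\operatorname{span}(\partial_{y^i})$ with $c(\ell)=1$.*

*Then $\nabla t$ is timelike, the four-dimensional fields are analytic on the axis, and they extend analytically across a bifurcate Killing horizon at each horizon rod. The kernel on a horizon rod is spanned by a vector with $t$-component $1$. With this normalization, the surface gravity is given by $\kappa^2=-\alpha_{\rm horizon}/\alpha_{\rm axis}$, evaluated at either end of the rod.*

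*Proof.* By (i), $g^{tt}<0$, and the kernel on a horizon rod is transverse to the $(\varphi,y)$ directions. Since $\det g<0$, the normalized kernel vector has $c(\ell)=-\kappa^2<0$.

Consider an endpoint at which $\ell_1$ belongs to the axis and $\ell_2$ to the horizon; the other case is symmetric. Let $(\varphi',t,y')$ be the linear coordinates dual to $(\ell_1,\ell_2,\partial_y)$. By Lemma 1, $\hat{\mathbf g}$ equals

$$e^{2\hat\nu}\big(d\xi_1^2+\xi_1^2d\varphi'^2+d\xi_2^2-\kappa^2\xi_2^2dt^2\big)$$

plus a quadratic form in $\xi_1^2d\varphi'$, $\xi_2^2dt$ and $dy'$, with coefficients analytic in $(\xi_1^2,\xi_2^2)$. This is analytic and non-degenerate in the Cartesian coordinate $\xi_1e^{i\varphi'}$ and the Kruskal coordinates $\xi_2e^{\pm\kappa t}$. Interior points of rods require only one of these two substitutions. Since $G>0$ and $y\mapsto y'$ is a gauge transformation, the conclusions descend to four dimensions. ∎

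### 2.4 Static black holes and their forces

Let $\eta=\operatorname{diag}(1,1,-I_n)$ and $\langle x,x'\rangle=x^T\eta x'$. Given $\sigma>0$ and $p,q\in\mathbb R^n$ with $p\cdot q=0$, define the $\eta$-orthonormal vectors

$$u=(u_0,0,p),\quad v=(0,v_1,q),\qquad u_0=\sqrt{1+|p|^2},\quad v_1=\sqrt{1+|q|^2}.$$

In the prolate coordinates $\rho=\sqrt{\varrho(\varrho-2\sigma)}\sin\theta$, $z=(\varrho-\sigma)\cos\theta$, set

$$\begin{gathered}h=-dt^2+|dy|^2+\frac{2\sigma}\varrho(v_1dt-q\cdot dy)^2-\frac{2\sigma\,(p\cdot dy)^2}{\varrho+2\sigma|p|^2},\\ \omega=\big(0,\ 2\sigma u_0(1+\cos\theta)\,p\big).\end{gathered}\tag{10}$$

This is the familiar static charged black hole, with

$$\mathbf g=-f\,dt^2+f^{-1}\big(d\varrho^2+\varrho(\varrho-2\sigma)\,d\Omega^2\big),\qquad f=\frac{\varrho-2\sigma}{\sqrt{(\varrho+2\sigma|p|^2)(\varrho+2\sigma|q|^2)}}.$$

Its surface gravity is

$$\kappa=(4\sigma u_0v_1)^{-1}.\tag{11}$$

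For $n=1$ it is the magnetic ($q=0$) or electric ($p=0$) black hole of [14]. For $n=2$, identify $\mathbb R^2$ with $\mathbb C$. We say that the hole is of *dilaton–axion type* if $q=ip$. These are the black holes of [14, 13] and their duality rotations [26].

To each hole we attach the matrix $Q=2\sigma\,\eta(vv^T-uu^T)\eta$. For $N$ holes placed at $z_1<\dots<z_N$, define

$$k_{ij}=\tfrac18\operatorname{tr}(\eta Q_i\eta Q_j)=\frac{\sigma_i\sigma_j}2\Big(\langle u_i,u_j\rangle^2+\langle v_i,v_j\rangle^2-\langle u_i,v_j\rangle^2-\langle v_i,u_j\rangle^2\Big),\tag{12}$$

$$\mathcal F_i=\sum_{j\ne i}k_{ij}\frac{\operatorname{sgn}(z_j-z_i)}{(z_j-z_i)^2}.$$

In (12), $u_j$ and $v_j$ denote the vectors of the $j$-th hole. Note that $\sum_i\mathcal F_i=0$.

**Definition 2.** Fix $z_1<\dots<z_N$ and $\kappa_1,\dots,\kappa_N>0$. Let $p_j,q_j$ depend analytically on $s\in\mathbb R^{N-1}$ near $s_0$, with $p_j\cdot q_j=0$, and let $\sigma_j$ be determined by (11). We call $s_0$ a *non-degenerate equilibrium* if all the $\mathcal F_i$ vanish at $s_0$ and $\partial(\mathcal F_2,\dots,\mathcal F_N)/\partial s$ is invertible there.

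## 3. Vesture with Real Poles

### 3.1 The Lax system

As in [3], attach to each $\mathbf x$ the Riemann surface $\lambda^2-2\lambda(z-w)-\rho^2=0$. It is a sphere with coordinate $\lambda$, and its deck transformation is $\lambda\mapsto\tilde\lambda=-\rho^2/\lambda$. The function $r=\lambda+w-z$ satisfies $r^2=\rho^2+(z-w)^2$ and is odd under the deck transformation. Over $w=\infty$ we have $r/w=1$ at $\lambda=0$, and $r/w=-1$ at $\lambda=\infty$. Over $w_k$ lie the point

$$\lambda_k=z-w_k+r_k,$$

where $r=r_k$, and the point $\tilde\lambda_k$, where $r=-r_k$.

Differentiation at fixed $w$ is the operator

$$D=d+\frac{2\lambda(\rho\,d\rho+\lambda\,dz)}{\lambda^2+\rho^2}\,\partial_\lambda .$$

The Lax system is $D\Psi=\Theta\Psi$, with $\Theta$ determined from a $\lambda$-independent one-form $J$ by

$$\rho\Theta_\rho+\lambda\Theta_z=\rho J_\rho,\qquad\rho\Theta_z-\lambda\Theta_\rho=\rho J_z.\tag{13}$$

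If it has an invertible solution, then $D_\rho\Theta_z-D_z\Theta_\rho=[\Theta_\rho,\Theta_z]$. The coefficient of $\lambda$ in this identity, expanded at $\lambda=0$, is the divergence equation in (5).

Let $\Pi$ be the projection onto the coordinate $x^0$, and put $\Pi'=I-\Pi$. Our seed is flat space:

$$g_0=\rho^2\Pi-\eta\Pi',\qquad\Psi_0=\lambda\Pi+\Pi'.$$

### 3.2 Spectral data

**Definition 3.** A *spectral matrix* is a rational function

$$P(w)=-\eta+\sum_{k=1}^{2N}\frac{c_k\,a_ka_k^T}{w-w_k}$$

with $\det P\equiv1$, where the real numbers $c_k$ and the real vectors $a_k$ are non-zero.

Since the residues have rank one, all minors of $P$ have at most simple poles. By Jacobi's identity for complementary minors, the same is true of $S=P^{-1}$, so its residues have rank at most one. None of them vanishes, for otherwise $P$ would be regular at that point. Therefore

$$S(w)=-\eta+\sum_k\frac{c_k'\,b_kb_k^T}{w-w_k}=-\eta+\frac{S_1}w+O(w^{-2}).$$

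Let $P^{(l)},S^{(l)}$ be the constant terms of the Laurent series at $w_l$. The polar part of $PS=I$ gives $a_l^Tb_l=0$, and shows that there is a unique number $C_{ll}$ with

$$a_l^TS^{(l)}=C_{ll}\,c'_l\,b_l^T,\qquad P^{(l)}b_l=-C_{ll}\,c_l\,a_l.\tag{14}$$

For $k\ne l$ put $C_{kl}=a_k^Tb_l/(w_l-w_k)$. Let $A$ be the matrix with rows $a_k^T$. Let $B$ and $Z$ have columns $b_k$ and $c_ka_k$ respectively, and let $W=\operatorname{diag}(w_k)$. Then

$$CW-WC=AB,\qquad ZC=\eta B.\tag{15}$$

The first equation in (14) yields the following criterion. For a row vector $\psi=c\,a_l^T/(w-w_l)+\psi^{(l)}+O(w-w_l)$,

$$\psi S\ \text{is regular at }w_l\iff c\,C_{ll}+\psi^{(l)}b_l=0.\tag{16}$$

### 3.3 Algebraic solution of the vesture problem

Set $R=\operatorname{diag}(r_k)$, $\Lambda=\operatorname{diag}(\lambda_k)$ and $E=\Pi'-\Pi$. Our linear system, for an $(n+2)\times2N$ matrix $U$, is

$$U\Gamma=-\beta,\qquad\Gamma=RC+CR+AEB,\qquad\beta=\Pi B\Lambda+\Pi'B.\tag{17}$$

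**THEOREM 1.** *Wherever $\rho>0$ and $\Gamma$ is invertible, the matrix*

$$g=\big(\rho^2I+2U(R+W-z)A\big)\Pi-(I+2UA)\Pi'(\eta+2S_1\Pi)\tag{18}$$

*is symmetric, has determinant $-\rho^2$, and solves (5). If $\Gamma$ is invertible on the closed half-plane, then $g$ is rod-analytic.*

*Proof.* Define

$$\Psi=\Psi_0+U\big[(r+R)(w-W)^{-1}A+AE\big],\qquad\chi=\Psi\Psi_0^{-1}.$$

The bracket is regular at each $\tilde\lambda_k$ and has simple poles at the $\lambda_k$. It equals $-2A\Pi$ at $\lambda=\infty$ and $2A\Pi'$ at $\lambda=0$. So the dressing matrix $\chi$ is holomorphic away from the $\lambda_k$, and $\chi(\infty)=I$. As $\lambda\to0$ we have $w\sim\rho^2/2\lambda$, and

$$\frac{r+r_k}{w-w_k}-1=\frac{\lambda+r_k+w_k-z}{w-w_k}.$$

It follows that

$$\chi(0)\Pi'=(I+2UA)\Pi',\qquad\rho^2\chi(0)\Pi=\big(\rho^2I+2U(R+W-z)A\big)\Pi.\tag{19}$$

Near $\lambda_l$ we may use $w$ as a coordinate. Since $a_l^Tb_l=0$, condition (16) for the rows of $\Psi$ is exactly the $l$-th column of (17). Hence $\Psi S$ is regular at $\lambda_l$. Because $\det S=1$, the function $\det\chi$ has no poles. Thus $\det\chi=1$ and $\det\Psi=\lambda$.

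Now consider $\Psi(\lambda)S(w)\Psi(\tilde\lambda)^T$. It is regular at each $\lambda_l$. As $\lambda\to0$ we have $\tilde\lambda/w\to-2$, so it tends to

$$\chi(0)\big(g_0-2\Pi'S_1\Pi\big),\tag{20}$$

which equals (18) by (19). The deck transformation takes the product to its transpose, so it is regular at $\tilde\lambda_l$ and at $\infty$ too. By Liouville's theorem it is constant. Therefore $g=g^T$ and $\det g=\lambda\tilde\lambda=-\rho^2$.

Finally let $\Theta=D\Psi\,\Psi^{-1}$. This also equals $D(\Psi S)(\Psi S)^{-1}$, so it is regular at the $\lambda_l$. The expression

$$\Theta=D\chi\,\chi^{-1}+\frac{2(\rho\,d\rho+\lambda\,dz)}{\lambda^2+\rho^2}\,\chi\Pi\chi^{-1}$$

shows that it is regular at $0$ and vanishes at $\infty$. The operators $\rho D_\rho+\lambda D_z$ and $\rho D_z-\lambda D_\rho$ have no poles at $\lambda=\pm i\rho$. Hence the left sides of (13) are independent of $\lambda$, and (13) holds with $J=\Theta|_{\lambda=0}$. Differentiating (20) gives $dg=Jg$, and (5) follows. The last assertion is evident from (17) and (18). ∎

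We will mostly use the columns

$$g\Pi'=-(I+2UA)\eta\Pi'.\tag{21}$$

On the lowest axis rod $\Lambda=0$, so row $0$ of both $U$ and $g$ vanishes. The kernel there is spanned by $\partial_\varphi$.

### 3.4 A single black hole

Let $u,v$ be $\eta$-orthonormal, with $\langle u,u\rangle=\langle v,v\rangle=1$, and put

$$P(w)=-\eta+\frac{2\sigma\,vv^T}{w+\sigma}-\frac{2\sigma\,uu^T}{w-\sigma}.\tag{22}$$

The matrix $-\eta P$ multiplies $\eta u$ by $(w+\sigma)/(w-\sigma)$ and $\eta v$ by the reciprocal, and it fixes their $\eta$-orthogonal complement. So $P$ is a spectral matrix, with

$$(a_1,a_2)=(v,u),\quad(b_1,b_2)=(\eta u,\eta v),\quad C=\frac1{2\sigma}\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad BC^{-1}A\eta=Q.\tag{23}$$

For the vectors of Section 2.4, using $r_1+r_2=2(\varrho-\sigma)$, we find

$$\Gamma=\frac1\sigma\begin{pmatrix}0&\varrho\\-\varrho-2\sigma|p|^2&0\end{pmatrix}.\tag{24}$$

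This is invertible for all $\varrho\ge2\sigma$. Since $\lambda_1=\varrho(1+\cos\theta)$, the columns of $U$ are

$$-\frac\sigma\varrho\,(0,v_1,-q),\qquad\frac\sigma{\varrho+2\sigma|p|^2}\big(u_0\varrho(1+\cos\theta),0,-p\big),$$

and (21) reproduces the static black hole (10).

For $n=2$, let $\mathcal J(x^0,x^1,x^2,x^3)=(-x^1,x^0,-x^3,x^2)$. The word *symplectic* will refer to the form

$$\Sigma=\langle\mathcal J\,\cdot\,,\cdot\,\rangle=dx^0\wedge dx^1-dx^2\wedge dx^3.$$

A hole of dilaton–axion type has $v=\mathcal Ju$. In that case the plane of $\eta u,\eta v$ and its $\eta$-orthogonal complement are also $\Sigma$-orthogonal. Since $-\eta$ is symplectic, so is (22).

### 3.5 Widely separated black holes

Fix a non-degenerate equilibrium $s_0$, with positions $z_j$ and surface gravities $\kappa_j$. We introduce parameters $\pi=(\vartheta,s,\tilde\kappa)$ near $\pi_0=(0,s_0,\kappa)$, where $\vartheta,\tilde\kappa\in\mathbb R^N$. The $j$-th hole has charges $p_j(s),q_j(s)$, and $\sigma_j$ is determined from $\tilde\kappa_j$ by (11). We then rotate both of its vectors $u,v$ through the angle $\vartheta_j$ in the $(x^0,x^1)$ plane. This rotation commutes with $\eta$ and $\mathcal J$, and it gives

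$$(Q_j)_{01}=-\sigma_j\big(2+|p_j|^2+|q_j|^2\big)\sin2\vartheta_j.\tag{25}$$

For small $\varepsilon>0$ we place the poles at

$$w_{2j-1}=z_j/\varepsilon-\sigma_j,\qquad w_{2j}=z_j/\varepsilon+\sigma_j.$$

The numbers $(w_k-w_l)^{-1}$ extend analytically to $\varepsilon=0$, and vanish there when $k$ and $l$ belong to different holes.

**Lemma 2.** *There are spectral matrices with these poles for which $A$, $B$, $C$ and $S_1$ are analytic in $(\varepsilon,\pi)$ near $(0,\pi_0)$. At $\varepsilon=0$ the matrix $C$ is block diagonal, and the blocks $A_j,B_j,C_j$ are given by (23). If all the holes are of dilaton–axion type for all $s$, the spectral matrices can be chosen symplectic.*

*Proof.* Regard the residues of $P$ as variables in the manifold of symmetric rank-one matrices. The condition $\det P\equiv1$ says that the $2N$ residues of $\det P$ vanish. These are polynomials in the residues of $P$ and the numbers $(w_k-w_l)^{-1}$, and at $\varepsilon=0$ they decouple into the conditions for the individual holes.

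Replace the coefficients $2\sigma,-2\sigma$ in (22) by $c_1,c_2$. The determinant becomes

$$\Big(1-\frac{c_1}{w+\sigma}\Big)\Big(1-\frac{c_2}{w-\sigma}\Big),$$

and its differential at $(2\sigma,-2\sigma)$ is $-dc_1/(w-\sigma)-dc_2/(w+\sigma)$. So the $2N$ conditions have independent differentials. Near the base point their solutions form an analytic manifold $\mathcal Y$, on which $(\varepsilon,\sigma_1,\dots,\sigma_N)$ is a submersion. In local product coordinates for this submersion, we extend the family (22) from $\varepsilon=0$ by keeping the other coordinates fixed. The residues of $S=\operatorname{adj}P$ and the numbers $C_{ll}$ in (14) are then analytic as well.

For $n=2$, the map $P\mapsto\Sigma^{-1}P^{-1}\Sigma$ induces an analytic involution of $\mathcal Y$ that preserves $\varepsilon$ and the $\sigma_j$. Its fixed points are the symplectic matrices. They form a submanifold, tangent to the $+1$ eigenspace of the involution. The differential of an invariant function vanishes on the $-1$ eigenspace, so $(\varepsilon,\sigma_1,\dots,\sigma_N)$ remains a submersion on this submanifold. The same extension can therefore be made within it. ∎

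Let $\delta=\min_kr_k$ and $h_0=\operatorname{diag}(-1,I_n)$. We can now prove that the vesture is globally solvable.

**THEOREM 2.** *For $\pi$ near $\pi_0$ and small $\varepsilon>0$, the matrix $\Gamma$ is invertible on the closed half-plane. Moreover:*

*(a) There is $\delta_0$ such that for $\delta\ge\delta_0$, uniformly in the parameters,*

$$h=h_0+O(1/\delta),\qquad\omega=O(1),\qquad\nabla\omega=O(1/\delta).$$

*(b) On each compact range of the prolate coordinates $(\varrho/\sigma_j,\cos\theta)$ of the $j$-th hole, $g$ is analytic in these coordinates and in $(\varepsilon,\pi)$ near $(0,\pi_0)$. For $\varepsilon=0$ and $\vartheta=0$ it is the static black hole (10), up to a gauge transformation $y\mapsto y+\mathrm{const}\cdot\varphi$.*

*(c) Put $(\hat\rho,\hat z)=\varepsilon(\rho,z)$, and let $(\hat r_j,\theta_j)$ be polar coordinates about $(0,z_j)$. On compact subsets of the closed half-plane that avoid these $N$ points, $h$ and $\omega$ are analytic in $(\hat\rho^2,\hat z,\varepsilon,\pi)$, and*

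$$h_{ab}=(h_0)_{ab}+\varepsilon\sum_j\frac{(Q_j)_{ab}}{\hat r_j}+O(\varepsilon^2),\qquad(h_0\omega)_a=\sum_j(Q_j)_{0a}(1+\cos\theta_j)+O(\varepsilon).\tag{26}$$

*Proof.* (a) The triangle inequality gives $|r_k-r_l|\le|w_k-w_l|$. Hence $|(RC-CR)_{kl}|\le|a_k^Tb_l|$, and

$$\Gamma R^{-1}=2C+O(1/\delta)$$

uniformly. By Lemma 2, $C$ is close to an invertible block diagonal matrix. So for $\delta\ge\delta_0$ the matrix $\Gamma$ is invertible, with $\Gamma^{-1}=R^{-1}O(1)$.

Since $0\le\lambda_k\le2r_k$, we get $\Pi U=O(1)$ and $\Pi'U=O(1/\delta)$. The gradients of $\Gamma$ and $\beta$ are bounded, so $\nabla U=-(\nabla\beta+U\nabla\Gamma)\Gamma^{-1}=O(1/\delta)$. The estimates now follow from (21).

(b) Multiply by $\varepsilon$ those columns of (17) that belong to holes $i\ne j$. All coefficients are then analytic, including at $\varepsilon=0$. At $\varepsilon=0$, the columns of hole $i\ne j$ read

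$$2|z_i-z_j|\,U_iC_i=\begin{cases}-2|z_i-z_j|\,\Pi B_i,&i<j,\\0,&i>j.\end{cases}$$

The columns of hole $j$ read

$$U_j\Gamma_j+\sum_{i\ne j}U_iA_i\big(\operatorname{sgn}(j-i)I+E\big)B_j=-\beta_j,$$

where $\Gamma_j,\beta_j$ belong to the single hole. This system is block triangular. By (23) and (24) it is invertible on the given compact set, for $(\varepsilon,\pi)$ near $(0,\pi_0)$. Taking compact sets that cover $\{\delta\le\delta_0\}$, we conclude that $\Gamma$ is invertible everywhere.

To identify the limit, put

$$\mathfrak n=2\sum_{i<j}U_iA_i\Pi'=-2\sum_{i<j}\Pi Q_i\eta\Pi'.$$

The columns of hole $j$ become $U_j\Gamma_j=-(I+\mathfrak n)\beta_j$. If $g_j$ denotes the single-hole solution, (21) shows that $g$ and $(I+\mathfrak n)g_j(I+\mathfrak n)^T$ agree after right multiplication by $\Pi'$. Both are symmetric with determinant $-\rho^2$, and $\det h\not\equiv0$, so they are equal. If $\vartheta=0$, then $\mathfrak n_{01}=0$ by (25), and $\mathfrak n$ only shifts the coordinates $y$.

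(c) Here $\varepsilon\Gamma$ and $\varepsilon\Lambda$ are analytic. At $\varepsilon=0$ they are block diagonal, with blocks $2\hat r_jC_j$ and $\hat r_j(1+\cos\theta_j)I$. Insert this in (17) and (21), and use $B_jC_j^{-1}A_j\eta=Q_j$. ∎

### 3.6 Removal of strings and struts

By Theorems 1 and 2, Lemma 1 applies to $g$. On the $j$-th axis rod the kernel is spanned by a constant vector $\ell_j=\partial_\varphi-\omega^a_j\partial_a$, and $c(\ell_j)=e^{-2\gamma_j}$. Here $\omega_j$ and $\gamma_j$ are the values of $\omega$ and $\gamma$ at any point of that rod where $V>0$. We know that $\omega_0=0$, and we normalize $\nu$ so that $\gamma_0=0$. Hypothesis (ii) of Proposition 1 becomes

$$\omega^t_j=0,\qquad\gamma_j=0,\qquad j=1,\dots,N.$$

These conditions exclude Misner strings and struts respectively.

The condition $\gamma_N=0$ holds automatically. To see this, fix $\varepsilon$ and put $\cos\theta=z/|\mathbf x|$. Near infinity, $\Gamma/|\mathbf x|$ and $\Lambda/|\mathbf x|$ are analytic in $(|\mathbf x|^{-1},\cos\theta)$, with limits $2C$ and $(1+\cos\theta)I$. So $h$ and $\omega$ are analytic in the same variables, and

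$$h=h_0+O(|\mathbf x|^{-1}),\qquad\omega=\tfrac12(1+\cos\theta)\,\omega_N+O(|\mathbf x|^{-1}).\tag{27}$$

Since $\omega$ is constant on both outer rods, $\rho^{-1}\nabla\omega=O(|\mathbf x|^{-2})$. Integrating (8) along large semicircles shows that $\gamma$ is $|\mathbf x|^{-2}$ times an analytic function of $(|\mathbf x|^{-1},\cos\theta)$. In particular the constant $\gamma_N$ vanishes.

We compute the other constants in the region of Theorem 2(c). From (25) and (26),

$$\omega^t_j=2\sum_{i\le j}\sigma_i\big(2+|p_i|^2+|q_i|^2\big)\sin2\vartheta_i+O(\varepsilon).\tag{28}$$

To find $\gamma_j$, integrate (8) along a fixed arc in the $(\hat\rho,\hat z)$ half-plane joining rod $0$ to rod $j$. Because $\omega$ is constant on the rods, $\hat\rho^{-1}d\omega$ is analytic up to the ends of the arc. Hence $\varepsilon^{-2}\mathcal T$ and $\varepsilon^{-2}\gamma_j$ are analytic in the parameters.

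Since $\operatorname{tr}\eta Q_i=0$, formula (26) gives $\log V=\varepsilon\sum_i(Q_i)_{00}/\hat r_i+O(\varepsilon^2)$. Also, $\hat\rho^{-1}d\cos\theta_i$ is $d(1/\hat r_i)$ rotated through a right angle, and this rotation reverses the sign of a trace-free quadratic form. Modulo its trace, therefore, the leading term of $\varepsilon^{-2}\mathcal T$ is a sum of the products $d(1/\hat r_i)\,d(1/\hat r_l)$ with coefficients

$$h_0^{ab}h_0^{cd}(Q_i)_{ac}(Q_l)_{bd}+(Q_i)_{00}(Q_l)_{00}-2h_0^{ab}(Q_i)_{0a}(Q_l)_{0b}=\operatorname{tr}(\eta Q_i\eta Q_l)=8k_{il}.$$

To this order (8) is Weyl's quadrature for point masses, with $k_{il}$ in place of $m_im_l$. Its solution, as differentiation confirms, is

$$\varepsilon^{-2}\gamma=-\sum_i\frac{k_{ii}\,\hat\rho^2}{2\hat r_i^4}+2\sum_{i<l}k_{il}\,\frac{\cos(\theta_i-\theta_l)-1}{(z_i-z_l)^2}+O(\varepsilon).$$

On the $j$-th axis rod this gives

$$\varepsilon^{-2}\gamma_j=-4\sum_{i\le j<l}\frac{k_{il}}{(z_i-z_l)^2}+O(\varepsilon)=-4\sum_{i\le j}\mathcal F_i+O(\varepsilon).\tag{29}$$

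Consider the $2N-1$ analytic equations

$$\omega_1^t=\dots=\omega^t_N=0,\qquad\varepsilon^{-2}\gamma_1=\dots=\varepsilon^{-2}\gamma_{N-1}=0.$$

They hold at $(0,\pi_0)$. Their Jacobian in $(\vartheta,s)$ is block triangular there, and it is invertible by (28), (29) and Definition 2. The implicit function theorem gives analytic solutions $\vartheta(\varepsilon,\tilde\kappa)$ and $s(\varepsilon,\tilde\kappa)$, and (28) shows that $\vartheta(0,\tilde\kappa)=0$. From now on we restrict to this family, for which hypothesis (ii) holds.

### 3.7 Global regularity

We next verify hypothesis (i), beginning far from the horizons. We claim that $|\omega^t|\le\mathrm{const}\cdot\rho/\delta$ for large $\delta$, uniformly in the parameters. For $\rho\ge\delta/2$ this holds because $\omega$ is bounded. For $\rho\le\delta/2$, integrate the bound on $\nabla\omega$ in Theorem 2(a) along the horizontal segment to the axis, where $\omega^t=0$. It follows that

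$$G=I+O(1/\delta),\qquad -X/\rho^2=g^{tt}=h^{tt}+V(\omega^t)^2/\rho^2=-1+O(1/\delta).$$

So (i) holds for $\delta\ge\delta_1$, with $\delta_1$ independent of $\varepsilon$.

The set $\delta\le\delta_1$ is covered by $N$ compact regions of the kind in Theorem 2(b). In each of them $X$ is analytic and, by (ii), vanishes at $\cos\theta=\pm1$. Thus $X/\sin^2\theta$ is analytic in the coordinates and the parameters. At $\varepsilon=0$, formula (10) gives $G>0$ and

$$X/\sin^2\theta=\Delta\,\varrho\,(\varrho+2\sigma_j|p_j|^2)>0.$$

Both inequalities persist for small $\varepsilon$. This proves (i), and Proposition 1 applies.

At infinity, $\omega^t$ and $\gamma$ are analytic in $(|\mathbf x|^{-1},\cos\theta)$ and vanish at $\cos\theta=\pm1$. By (27) and the discussion following it, they are analytic multiples of $|\mathbf x|^{-1}\sin^2\theta$ and $|\mathbf x|^{-2}\sin^2\theta$ respectively. Together with (7), (27) and the bound on $\rho^{-1}\nabla\omega$, this is the asymptotic flatness required in Definition 1.

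The lapse of the foliation by $t$ is bounded, and it vanishes linearly in the distance to the bifurcation spheres. The shift is tangent to the orbits of $\partial_\varphi$. A causal curve therefore cannot reach a horizon or infinity in finite $t$, so the level sets of $t$ are Cauchy surfaces.

Finally, Proposition 1 expresses the surface gravities in terms of $g$ near the ends of the horizon rods. By Theorem 2(b) they are analytic in $(\varepsilon,\tilde\kappa)$ and equal $\tilde\kappa_j$ at $\varepsilon=0$. A second use of the implicit function theorem determines $\tilde\kappa(\varepsilon)$ so that they equal $\kappa_j$ exactly. This completes the proof of the following theorem.

**THEOREM 3.** *Let $s_0$ be a non-degenerate equilibrium with positions $z_j$ and surface gravities $\kappa_j$. For every sufficiently small $\varepsilon>0$, the theory (3) has a regular equilibrium of $N$ non-degenerate black holes, given by (17) and (18). Its horizon rods are centered at $z_j/\varepsilon$, and its surface gravities are $\kappa_j$. As $\varepsilon\to0$, the matrix $g$ converges near the $j$-th horizon, up to gauge, to that of the static black hole with charges $p_j(s_0),q_j(s_0)$. If the holes are of dilaton–axion type for all $s$, the spectral matrix can be taken symplectic.*

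## 4. Applications: Black Holes in Equilibrium

### 4.1 Agreement with earlier results

For uncharged holes, $k_{ij}=\sigma_i\sigma_j$ is the product of the masses, and (29) is the large-distance form of the strut of Bach and Weyl [2]. All forces are attractive and there is no equilibrium, in accordance with [15]. For holes with identical parameters, $k_{ij}=\sigma^2$. This vanishes only in the extremal limit, where one finds the known superpositions of Majumdar–Papapetrou type. The equilibria below come from the two negative terms in (12), which couple the electric charge of one hole to the magnetic charge of another.

### 4.2 Kaluza–Klein theory

Let $n=1$. For a magnetic hole with parameter $p$ and an electric hole with parameter $q$, formula (12) gives

$$k_{12}=\tfrac12\sigma_1\sigma_2\big(2+p^2+q^2-p^2q^2\big).$$

Such a pair is in non-degenerate equilibrium whenever $(p^2-1)(q^2-1)=3$. More generally:

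**THEOREM 4.** *Let $N\ge2$, $z_1<\dots<z_N$ and $\kappa_1,\dots,\kappa_N>0$ be arbitrary. For every sufficiently small $\varepsilon>0$, the theory (1) has a regular equilibrium of $N$ non-degenerate black holes with horizon rods centered at $z_j/\varepsilon$ and surface gravities $\kappa_j$.*

*Proof.* Take $(p_1,q_1)=(1/\tau,0)$ with $\tau>0$, and $(p_j,q_j)=(0,s_j)$ for $j\ge2$. By (11), $\sigma_1=\tau/(4\kappa_1\sqrt{1+\tau^2})$. The coefficients $k_{ij}$ with $i,j\ge2$ do not depend on $\tau$. So for $j\ge2$ the function $\tau\mathcal F_j$ extends analytically to $\tau=0$, with value

$$-\frac{\sigma_j\,(1-s_j^2)}{8\kappa_1(z_j-z_1)^2}.$$

These $N-1$ functions have a non-degenerate zero at $s_2=\dots=s_N=1$, and this zero persists for small $\tau>0$. Fix such a $\tau$ and apply Theorem 3. ∎

### 4.3 The dilaton–axion system

Let $n=2$. We must first check that a symplectic spectral matrix produces a solution of (2).

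We use Maison's form of the vacuum equations [21]. Where $V\neq0$, equation (5) implies the local existence of twist potentials $\psi_a$ with

$$\partial_z\psi=-V\rho^{-1}h\,\partial_\rho\omega,\qquad\partial_\rho\psi=V\rho^{-1}h\,\partial_z\omega.$$

It also implies that the matrix $\mathcal M$ of the quadratic form

$$-V^{-1}(x^0+\psi_ax^a)^2+h_{ab}x^ax^b\tag{30}$$

is another solution of (5).

**Proposition 2.** *If $P$ is symplectic, the solution in Theorem 3 satisfies (4), for a suitable orientation.*

*Proof.* We first show that $\mathcal M(0,z)=S(z)$ for large negative $z$. On that part of the axis $R=W-z$, so (15) gives $CR-RC=AB$ and $\Gamma=2(CR-A\Pi B)$. Put $T=B(CR)^{-1}A$. By (15),

$$P(z)=-\eta\big(I+B(RC)^{-1}A\big).$$

Therefore

$$S(z)=(T-I)\eta,\qquad2\Gamma^{-1}A=(CR)^{-1}A\,(I-\Pi T)^{-1}.$$

Let $e_A$ denote the standard basis and put $\mu_b=S_{0b}/S_{00}$. Then $(I-\Pi T)^{-1}\eta e_b=\eta(e_b-\mu_be_0)$ for $b\ge1$. Near the axis $\Lambda=\frac12\rho^2R^{-1}+O(\rho^4)$, and $dT/dz=BR^{-2}C^{-1}A$. Formula (21) now yields

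$$h_{ab}=S_{ab}-S_{a0}\mu_b+O(\rho^2),\qquad g_{0b}=\tfrac12\rho^2S_{00}\,\frac{d\mu_b}{dz}+O(\rho^4).$$

Since $\det S=1$, on the axis we obtain $V=-1/S_{00}$ and $\partial_z\psi=d\mu/dz$. Choosing the constants of integration so that $\psi=\mu$ there, we get $\mathcal M=S$.

Both $\mathcal M$ and $\Sigma^{-1}\mathcal M^{-1}\Sigma$ solve (5), are analytic in $(\rho^2,z)$, and equal $S$ on this part of the axis. Equation (5) determines the Taylor coefficients in $\rho^2$ recursively from the axis values. So $\mathcal M$ is symplectic on an open set, on which we may assume that $\partial_t$ is timelike.

Write

$$h=-(V/\Delta)\,dt^2+G_{ij}(dy^i+\mathcal A^i_t\,dt)(dy^j+\mathcal A^j_t\,dt).$$

In the block order $(\varphi,y,t)$, formula (30) is then a factorization $\mathcal M=\mathfrak u^T\mathfrak d\,\mathfrak u$, where $\mathfrak u$ is upper unitriangular and $\mathfrak d=\operatorname{diag}(-1/V,\,G,\,-V/\Delta)$. Such a factorization is unique, and its form is preserved by $Y\mapsto\Sigma^{-1}(Y^T)^{-1}\Sigma$. Hence $\mathfrak d$ and $\mathfrak u$ are both symplectic, which means that

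$$\Delta=1,\qquad\psi_{y^i}=\epsilon_{ij}\mathcal A^j_t.$$

Now

$$F^j=d\mathcal A_t^j\wedge(dt+\omega^td\varphi)+\big(d\omega^{y^j}+\mathcal A^j_t\,d\omega^t\big)\wedge d\varphi.$$

Let $\iota$ denote contraction with $\partial_t$. Then $\iota F^j=-d\mathcal A^j_t$. By (7), $\iota(G_{ij}{*F^j})=-d\psi_{y^i}$ for one choice of orientation. So the two-forms $\mathcal H_i=G_{ij}{*F^j}-\epsilon_{ij}F^j$ satisfy $\iota\mathcal H=0$.

Since $\det G=1$, we have $*\mathcal H=-\epsilon G^{-1}\mathcal H$, and hence $\iota{*\mathcal H}=0$ also. Thus $\mathcal H=0$ on our open set. By analyticity, (4) holds everywhere. ∎

A hole of dilaton–axion type has mass $m=\sigma(1+|p|^2)=1/(4\kappa)$. We describe its charge by the point $\zeta=p/\sqrt{1+|p|^2}$ of the open unit disk. The modulus $|\zeta|$ is the ratio of the charge to its extremal value, and $\arg\zeta$ is the duality angle. Formula (12) becomes

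$$k_{ij}=m_im_j\operatorname{Re}\big[(1-\zeta_i\bar\zeta_j)^2\big].\tag{31}$$

If $|\zeta_1\zeta_2|>1/\sqrt2$, this has simple zeros as a function of the relative duality angle. Two black holes of arbitrary masses can thus be balanced when each carries about $85\%$ of its extremal charge. For general $N$ we have:

**THEOREM 5.** *The statement of Theorem 4 also holds for the theory (2).*

*Proof.* Put $m_j=1/(4\kappa_j)$, $\zeta_1=(3+i)/4$, and $\zeta_j=(1-\tau)e^{is_j}$ for $j\ge2$. By (31) the forces are analytic in $(\tau,s)$ near the origin. There the coefficients $k_{jl}$ with $j,l\ge2$ vanish to second order, while

$$k_{1j}=m_1m_j\operatorname{Re}\frac{(1+i)^2}{16}=0,\qquad\frac{\partial k_{1j}}{\partial s_j}=m_1m_j\operatorname{Re}\big[-2i\,\bar\zeta_1(1-\bar\zeta_1)\big]=\frac{m_1m_j}4.$$

So $(\mathcal F_2,\dots,\mathcal F_N)$ vanishes at the origin, and its Jacobian in $s$ is diagonal and invertible. The zero persists and remains non-degenerate for small $\tau>0$, when all the $\zeta_j$ lie in the open disk. Fix such a $\tau$. Theorem 3 and Proposition 2 give a regular equilibrium satisfying (4), which solves (2) by Section 2.1. ∎

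### 4.4 Summary & Outlook

Vesture with real poles reduces the balance problem at large separation to an equilibrium problem for point particles. In Kaluza–Klein and dilaton–axion gravity the latter is solvable for any number of black holes, and the horizons may all have the same positive temperature. The solutions carry over to every theory that contains (1) or (2) as a consistent truncation, including ungauged $\mathcal N=4$ and $\mathcal N=8$ supergravity.

We have not addressed the stability of these equilibria, or how far they can be continued as the black holes approach each other. Since (18) is exact, the second question is a finite-dimensional one. The force law (12) also makes sense for particles that are not collinear, but realizing such equilibria would require a method that does not depend on axial symmetry.
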